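\documentclass[conference]{IEEEtran}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\nb}[1]{\langle #1 \rangle}

\begin{document}

\title{Linear Sketches Are Not Optimal for One-way Computation of XOR Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An \textit{XOR function} is a function $f(x+y)$ of two binary vectors held by different players. The first player can always send a linear sketch of $x$ over $\F_2$. Kannan, Mossel, Sanyal and Yaroslavtsev conjectured that no randomized one-way protocol does better, up to polylogarithmic factors. We disprove this conjecture. Using block designs, we construct total functions of $n$ bits that have one-way protocols of cost $O(\log n)$ but need linear sketches of length $n^{1/2-\epsilon}$, and others for which the two quantities are $(\log n)^{O(1)}$ and $n^{1-\epsilon}$. The construction works over every finite field. We also show that the gap is never more than exponential, and that it is at most quartic for three or more players.
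\end{abstract}

\section{Introduction}
Linear sketching is the standard way to compute a function of a sum of distributed inputs. Every party applies the same random matrix to its vector, and the results are added. A basic question is whether anything is lost by insisting on linearity.

This paper studies the smallest case of the question. Two players hold $x,y\in\F_2^n$. The first sends one message, and the second must output $f(x+y)$. Montanaro and Osborne \cite{MO} showed that linear messages are optimal for deterministic protocols. Kannan, Mossel, Sanyal and Yaroslavtsev \cite{KMSY} conjectured the same for randomized protocols, up to polylogarithmic factors. They proved a version for uniformly distributed inputs and verified the conjecture for several classes of functions, including polynomials of low degree. Hosseini, Lovett and Yaroslavtsev \cite{HLY} proved that sketches are optimal up to a constant factor when the input is split among a number of players linear in $n$. Over the integers, streaming algorithms that tolerate very long streams can be replaced by sketches \cite{LNW}, while separations are known for restricted streams \cite{KP}. To our knowledge, the two-player conjecture has remained open.

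Our starting point is the work of Tripathy and Ramamoorthy \cite{TR} on sum-networks. They place a symbol on each block of a design with block size $k$ and form, at each point, the sum over the blocks through that point. Adding these sums along one block counts that block $k$ times and each neighboring block once. Hence the characteristic of the field decides whether the symbol of the block can be isolated. In \cite{TR}, being able to isolate it drives the capacity down. Here it gives a short protocol. We arrange that isolation fails in the characteristic of the inputs, and we let the players compute in another characteristic.

The closest earlier use of a foreign characteristic is in index coding, where Lubetzky and Stav \cite{LS} used it to beat binary linear codes (see also \cite{BKL}). Our rank estimate uses the set systems of Frankl and Wilson \cite{FW} in the manner of \cite{Alon,LS}. A receiver in index coding is given part of the sender's input, whereas our second player has no such guarantee. The link is that $x_i+y_i=0$ is an equality between two symbols, and an equality survives any relabeling of the alphabet.

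\subsection{Main contribution}
\noindent $\bullet~$ We disprove the conjecture of \cite{KMSY}, and its analogue over every finite field. For each integer $t\ge1$ and each $\epsilon>0$, we give explicit total functions with one-way cost $O(\log^t n)$ that need sketches of length $n^{t/(t+1)-\epsilon}$ (Theorem~\ref{thm:main}).

\noindent $\bullet~$ We determine the order of the worst gap. Among functions of one-way cost at most $c$, the largest sketch length needed is $2^{\Theta(c)}$ (Theorem~\ref{thm:exp}).

\noindent $\bullet~$ We show that a superpolynomial gap occurs only for two players. A protocol of cost $c\ge1$ for three or more players yields a sketch of length $O(c^4)$ (Theorem~\ref{thm:three}).

Section~\ref{sec:problem} defines the two models, and Section~\ref{sec:construction} defines our functions. We bound their sketch length in Section~\ref{sec:lower} and give the protocol in Section~\ref{sec:protocol}. Section~\ref{sec:limits} contains the results that hold for all functions.

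\section{Problem formulation}
\label{sec:problem}
Fix a finite field $\calF$ of characteristic $p$, and let $f:\calF^n\to\{0,1\}$. Logarithms are to base $2$ unless stated otherwise.
\begin{itemize}
\item A \textit{linear sketch} of length $s$ is a random pair $(A,\psi)$, where $A\in\calF^{s\times n}$ and $\psi:\calF^s\to\{0,1\}$ is an arbitrary map. Its error is the maximum over $z\in\calF^n$ of $\Pr[\psi(Az)\ne f(z)]$. We write $L(f)$ for the least length of a sketch with error at most $1/3$.
\item In a \textit{one-way protocol} for $m$ players, player $i$ holds $x_i\in\calF^n$, and all players see the same random coins. Players $1,\dots,m-1$ speak once each, in this order. Each message has a fixed length and is heard by all later players. Player $m$ then outputs a guess for $f(x_1+\dots+x_m)$. The cost is the total number of bits sent. We write $R_m(f)$ for the least cost of a protocol that errs with probability at most $1/3$ on every input.
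\end{itemize}
If each player announces $Ax_i$, the last player can evaluate the sketch of the sum. Hence
\[
R_m(f)\le (m-1)\lceil\log|\calF|\rceil\, L(f).
\]
The conjecture of \cite{KMSY} is that for $\calF=\F_2$ and every nonconstant $f$,
\begin{equation}
\label{eq:conj}
L(f)\le R_2(f)\cdot(\log n)^{O(1)} .
\end{equation}

\section{Construction using complete designs}
\label{sec:construction}
The parameters are an integer $t\ge1$, a power $Q\ge2$ of $p$, and an integer $v>k$, where
\[
k=(t+1)Q-1 .
\]
We use the complete design with the following components.
\begin{itemize}
\item \textit{Points}: the set $P=\{1,\dots,v\}$.
\item \textit{Blocks}: the set $\calB$ of all $k$-subsets of $P$. Its size is $b=\binom vk$.
\end{itemize}
Let $\ell$ be the least prime with $\ell>\max(t,2)$ and $\ell\neq p$. Define the integer polynomial
\[
g(X)=\prod_{j=1}^{t}\bigl(X-(jQ-1)\bigr).
\]
The \textit{neighbors} of a block $B$ are the members of
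\[
\nb{B}=\{B'\in\calB:\ g(|B\cap B'|)\equiv0 \pmod \ell\}.
\]
This definition has two properties.
\begin{enumerate}
\item[(N1)] $B\notin\nb B$. Indeed, $g(k)=t!\,Q^t$ is not divisible by $\ell$.
\item[(N2)] If $B'\ne B$ and $|B\cap B'|\equiv-1\pmod Q$, then $B'\in\nb B$. Indeed, $0\le|B\cap B'|<k$ forces $|B\cap B'|=jQ-1$ for some $1\le j\le t$.
\end{enumerate}

As in \cite{TR}, there is one input symbol for each point and one for each block. Thus $n=v+b$, and $z\in\calF^n$ has coordinates $z_i$ for $i\in P$ and $z_B$ for $B\in\calB$. Put $S(z)=\{i\in P:z_i\ne0\}$. We set $f(z)=1$ if both of the following hold, and $f(z)=0$ otherwise.
\begin{enumerate}
\item The set $B=S(z)$ is a block.
\item There is a block $B'\notin\nb B$ with $z_{B'}\ne0$.
\end{enumerate}
So the point coordinates name a block, and $f$ tests whether any block other than its neighbors carries a nonzero symbol.

\begin{example}
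\label{ex:main}
Take $\calF=\F_2$, $t=1$, $Q=4$ and $v=100$. Then $k=7$, $\ell=3$ and $g(X)=X-3$. An input describes a set $S\subseteq P$ and a family of $7$-subsets of $P$. The function equals $1$ when $|S|=7$ and some member of the family meets $S$ in a number of points not divisible by $3$.
\end{example}

\section{Lower bound on sketch length for constructed function}
\label{sec:lower}
For a matrix $A\in\calF^{s\times n}$, let $a_B\in\calF^s$ be the column indexed by the block $B$. We say that $A$ \textit{isolates} $B$ if
\[
a_B\notin\operatorname{span}\{a_{B'}:B'\in\nb B\}.
\]
For $B\in\calB$ and $\sigma\in\{0,1\}$, define a random input $Z^{B,\sigma}$ as follows.
\begin{itemize}
\item The point coordinates form the indicator vector of $B$.
\item The coordinates indexed by $\nb B$ are independent and uniform over $\calF$.
\item The coordinate indexed by $B$ equals $\sigma$, and all other block coordinates are zero.
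\end{itemize}
By (N1) this is well defined, and $f(Z^{B,\sigma})=\sigma$ always. The next two lemmas say that a sketch must isolate $B$ to learn anything about $\sigma$, and that a short sketch isolates few blocks. They are proved in Appendices~\ref{app:hide} and~\ref{app:few}.

\begin{lemma}
\label{lem:hide}
If $A$ does not isolate $B$, then $AZ^{B,0}$ and $AZ^{B,1}$ have the same distribution.
\end{lemma}

\begin{lemma}
\label{lem:few}
A matrix $A\in\calF^{s\times n}$ isolates at most $s\binom{v}{Q-1}$ blocks.
\end{lemma}

\begin{theorem}
\label{thm:lower}
A linear sketch for $f$ with error at most $\frac12-\delta$ has length at least $2\delta\binom vk\big/\binom v{Q-1}$. In particular,
\[
L(f)\ge\frac13\binom vk\Big/\binom v{Q-1}.
\]
\end{theorem}
\begin{IEEEproof}
Choose $B$ and $\sigma$ uniformly and independently, and apply the sketch to $Z^{B,\sigma}$. It returns $\sigma$ with probability at least $\frac12+\delta$. By averaging, the same is true for some fixed pair $(A,\psi)$.

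Let $\beta$ be the fraction of blocks that $A$ isolates. Conditioned on a block that is not isolated, the success probability is exactly $\frac12$ by Lemma~\ref{lem:hide}. Therefore
\[
\tfrac12+\delta\le\beta+\tfrac12(1-\beta),
\]
so $\beta\ge2\delta$. Lemma~\ref{lem:few} now gives $2\delta b\le s\binom v{Q-1}$.
\end{IEEEproof}

\section{One-way protocol for constructed function}
\label{sec:protocol}
Let the two players hold $x$ and $y$, and put $z=x+y$. The first player sends its point coordinates, so the second player learns $S(z)$. If $S(z)$ is not a block, the output is $0$. Otherwise we write $B=S(z)$.

The block coordinates are first moved to the field $\F_\ell$. The shared coins select independent, uniformly random maps $\rho_{B'}:\calF\to\F_\ell$, one for each block $B'$. Define
\[
w_{B'}=\rho_{B'}(x_{B'})-\rho_{B'}(-y_{B'})\in\F_\ell .
\]
These variables are independent. If $z_{B'}=0$, the two arguments are equal and $w_{B'}=0$. If $z_{B'}\ne0$, they differ and $w_{B'}$ is uniform. The second player will compute
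\begin{equation}
\label{eq:test}
\Delta=\sum_{B'\in\calB}g(|B\cap B'|)\,w_{B'}\in\F_\ell
\end{equation}
and output $1$ if and only if $\Delta\ne0$. The first player must make this possible without knowing $B$.

\subsection{Case when $t=1$}
The first player sends the $v+1$ field elements
\[
Y_\emptyset=\sum_{B'\in\calB}\rho_{B'}(x_{B'}),\qquad
Y_{i}=\sum_{B'\ni i}\rho_{B'}(x_{B'})\quad(i\in P).
\]
The $Y_i$ are the point sums of \cite{TR}, taken over $\F_\ell$. The second player forms the same sums $Y'_\emptyset$ and $Y'_i$ from the values $\rho_{B'}(-y_{B'})$. Summing along $B$ counts each block $B'$ exactly $|B\cap B'|$ times, so
\[
\Delta=\sum_{i\in B}(Y_i-Y'_i)-(Q-1)(Y_\emptyset-Y'_\emptyset).
\]
The neighbors of $B$ cancel, and $B$ is left with the coefficient $k-(Q-1)=Q$. This coefficient is invertible in $\F_\ell$, although it vanishes in $\calF$.

\subsection{Case of general $t$}
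For every $I\subseteq P$ with $|I|\le t$, the first player sends
\[
Y_I=\sum_{B'\supseteq I}\rho_{B'}(x_{B'}),
\]
and the second player forms $Y'_I$ as before. Since $g$ is an integer polynomial of degree $t$, there are integers $\gamma_0,\dots,\gamma_t$ with $g(X)=\sum_{j}\gamma_j\binom Xj$. Exchanging the order of summation gives
\begin{align*}
\sum_{\substack{I\subseteq B\\|I|\le t}}\gamma_{|I|}(Y_I-Y'_I)
&=\sum_{B'\in\calB}w_{B'}\sum_{j=0}^t\gamma_j\binom{|B\cap B'|}{j}\\
&=\Delta .
\end{align*}

\begin{theorem}
\label{thm:protocol}
The function $f$ satisfies
\[
R_2(f)\le v\lceil\log|\calF|\rceil+\lceil\log\ell\rceil\sum_{j=0}^t\binom vj .
\]
\end{theorem}
\begin{IEEEproof}
The right side is the length of the message described above. The output is correct when $S(z)$ is not a block, so suppose that $B=S(z)$ is one. The coefficient of $w_{B'}$ in \eqref{eq:test} is nonzero in $\F_\ell$ exactly when $B'\notin\nb B$.

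If $f(z)=0$, then $w_{B'}=0$ for all such $B'$, so $\Delta=0$. If $f(z)=1$, then some such $w_{B'}$ is uniform and independent of the other terms. In that case $\Delta$ is uniform, and the error probability is $1/\ell\le1/3$.
\end{IEEEproof}

The error is one-sided. The protocol also works, at twice the cost, if both players send simultaneous messages to a referee.

\begin{example}
For the function of Example~\ref{ex:main}, the message consists of $100$ bits and $101$ elements of $\F_3$, so $R_2(f)\le302$. Theorem~\ref{thm:lower} gives $L(f)\ge\frac13\binom{100}{7}/\binom{100}{3}>32000$.
\end{example}

\subsection{Functions with an exponential gap}
We now let $v$ grow in proportion to $Q$.

\begin{theorem}
\label{thm:main}
Fix a finite field $\calF$, an integer $t\ge1$ and $0<\epsilon<1/2$. For infinitely many $n$ there is a function $f:\calF^n\to\{0,1\}$ with
\[
R_2(f)=O(\log^tn)\quad\text{and}\quad L(f)\ge n^{\frac t{t+1}-\epsilon}.
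\]
The implied constant depends only on $\calF$, $t$ and $\epsilon$. In particular, \eqref{eq:conj} is false.
\end{theorem}
\begin{IEEEproof}
Take $v=KQ$, where $K\ge2(t+1)$ is an integer constant and $Q$ runs through the powers of $p$. Then $Q\le k\le v/2$, and
\begin{equation}
\label{eq:b}
b\ge(v/k)^k\ge\bigl(K/(t+1)\bigr)^k\ge2^Q .
\end{equation}
Thus $v\le K\log n$. The prime $\ell$ depends only on $t$ and $p$, so Theorem~\ref{thm:protocol} gives $R_2(f)=O(v^t)=O(\log^tn)$.

Next, $\binom v{Q-1}\le\binom vQ\le(eK)^Q$. Together with \eqref{eq:b}, this yields
\[
\frac{\log\binom v{Q-1}}{\log b}\le\frac Qk\cdot\frac{\log(eK)}{\log(K/(t+1))}.
\]
The first factor tends to $1/(t+1)$ as $Q\to\infty$. The second tends to $1$ as $K\to\infty$. Fix $K$ so that the product is at most $1/(t+1)+\epsilon/2$ for all large $Q$. Since $v\le b$, we have $b\ge n/2$. For all large $Q$, Theorem~\ref{thm:lower} therefore gives
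\[
L(f)\ge\tfrac13\,b^{\frac t{t+1}-\frac\epsilon2}\ge n^{\frac t{t+1}-\epsilon}.
\]
\end{IEEEproof}

The choice of $1/3$ as the error does not matter. Repetition reduces the error of the protocol, and Theorem~\ref{thm:lower} covers every error below $1/2$.

\section{Limits on the gap for arbitrary functions}
\label{sec:limits}
In this section $f:\calF^n\to\{0,1\}$ is arbitrary. We use Fourier analysis on the additive group $G=\calF^n$, with norms and convolutions taken under the uniform probability measure. Thus $h=\sum_\chi\hat h(\chi)\chi$, and the Cauchy--Schwarz inequality and Parseval's identity give
\begin{equation}
\label{eq:cs}
\sum_\chi\bigl|\widehat{h_1*h_2}(\chi)\bigr|\le\|h_1\|_2\,\|h_2\|_2 .
\end{equation}
The value of a character $\chi$ at $z$ is determined by one $\calF$-linear form in $z$.

\subsection{Two players}
The upper bound in the next theorem uses the standard technique of sampling Fourier coefficients \cite{BS,Gro}.

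\begin{theorem}
\label{thm:exp}
Every $f$ satisfies $L(f)\le27\cdot2^{R_2(f)}$. Consequently, for fixed $\calF$ and $c\to\infty$, the maximum of $L(f)$ over all $n$ and all $f$ with $R_2(f)\le c$ is $2^{\Theta(c)}$.
\end{theorem}
\begin{IEEEproof}
Run a protocol of cost $c$ on the inputs $x$ and $z-x$, with $x$ uniform. Let $h(z)$ be the expectation of $(-1)^{\text{output}}$. Then $(-1)^{f(z)}h(z)\ge1/3$ for all $z$.

For fixed coins, let $C_\mu$ be the set of inputs $x$ that produce the message $\mu$. Let $\phi_\mu:G\to\{\pm1\}$ be the signed output of the second player on this message. Then $h$ is the average, over the coins, of $\sum_\mu1_{C_\mu}*\phi_\mu$. There are at most $2^c$ sets $C_\mu$ and they partition $G$, so
\[
\sum_\mu\|1_{C_\mu}\|_2=\sum_\mu\sqrt{|C_\mu|/|G|}\le2^{c/2}.
\]
By \eqref{eq:cs}, $\Lambda=\sum_\chi|\hat h(\chi)|$ is at most $2^{c/2}$.

Draw $\chi$ with probability $|\hat h(\chi)|/\Lambda$. The real part of $\Lambda\chi(z)\hat h(\chi)/|\hat h(\chi)|$ has mean $h(z)$ and variance at most $2^c$. By Chebyshev's inequality, the average of $27\cdot2^c$ independent samples has the sign of $h(z)$ with probability at least $2/3$. Each sample needs one linear form, which proves the first claim.

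For the matching lower bound, use the functions of Theorem~\ref{thm:main} with $t=1$ and $\epsilon=1/4$. They have $R_2(f)=O(Q)$, and $L(f)\ge2^{Q/4}$ by \eqref{eq:b}. Successive values of $Q$ differ by the factor $p$. So for every large $c$, some $Q=\Omega(c)$ gives $R_2(f)\le c$.
\end{IEEEproof}

\subsection{Three or more players}
We follow \cite{HLY} in running the protocol on random shares of the input and conditioning on the messages. We then apply the following almost-periodicity statement. It comes from the work of Croot and Sisask \cite{CS} and Sanders \cite{San}; see also \cite{SS}. Appendix~\ref{app:period} proves the form that we need.

\begin{lemma}
\label{lem:period}
Let $0<\alpha\le1/2$, let $C,D\subseteq G$ each have at least $\alpha|G|$ elements, and let $\phi:G\to[0,1]$. Put
\[
h(z)=\E_{x\in C,\,y\in D}\ \phi(z-x-y).
\]
There is a function $h':G\to\mathbb R$, determined by $O(\log^4(1/\alpha))$ linear forms, such that $|h(z)-h'(z)|\le1/4$ for every $z\in G$. The implied constant is absolute.
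\end{lemma}

\begin{theorem}
\label{thm:three}
For every $f$ and every $m\ge3$,
\[
L(f)=O\bigl((R_m(f)+1)^4\bigr).
\]
\end{theorem}
\begin{IEEEproof}
One player can simulate players $2,\dots,m-1$ by giving input $0$ to all but one of them. Hence $R_3(f)\le R_m(f)$, and we may assume $m=3$. Repetition and a majority vote give a protocol with error at most $1/20$ and cost $c=O(R_3(f))$.

We generate the sketch as follows. Draw the coins and independent uniform inputs $x_1,x_2$, and record the two messages. Let $C$ be the set of inputs of the first player that produce the first message. Let $D$ be the set of inputs of the second player that produce the second message after hearing the first. Let $\phi:G\to\{0,1\}$ be the output of the third player on these messages. Define $h$ from $C$, $D$ and $\phi$ as in Lemma~\ref{lem:period}. None of these objects depends on $z$.

Given the coins and the messages, $(x_1,x_2)$ is uniform on $C\times D$. So $h(z)$ is the conditional probability of the output $1$ when $x_3=z-x_1-x_2$. It follows that $\E|h(z)-f(z)|\le1/20$ for every $z$. By Markov's inequality,
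\begin{equation}
\label{eq:markov}
\Pr\bigl[|h(z)-f(z)|\ge1/4\bigr]\le1/5 .
\end{equation}

Put $\alpha=2^{-c}/20$. For fixed coins there are at most $2^c$ message pairs, and each occurs with probability $|C||D|/|G|^2$. So with probability at least $19/20$, both $C$ and $D$ have at least $\alpha|G|$ elements. In that event the sketch consists of the $O((c+1)^4)$ forms of Lemma~\ref{lem:period}, and it outputs $1$ if and only if $h'(z)>1/2$. Otherwise it outputs $0$. By \eqref{eq:markov}, the error is at most $1/5+1/20<1/3$.
\end{IEEEproof}

In particular, the functions of Theorem~\ref{thm:main} with $t=1$ have $R_2(f)=O(\log n)$ and $R_3(f)=n^{\Omega(1)}$.

\section{Conclusion}
For two players, a randomized message can be exponentially shorter than every linear sketch over the field of the inputs, and the gap can be no larger. For three or more players, linear sketches are optimal up to a polynomial. We do not know whether the exponent $4$ in Theorem~\ref{thm:three} can be reduced to $1$. Our functions can be computed with $O(\log n)$ linear queries made in two rounds. They therefore leave open whether two-way protocols can be simulated by parity decision trees in the randomized setting, as they can in the deterministic one \cite{HHL}.

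\section{Appendix}
\subsection{Proof of Lemma \ref{lem:hide}}
\label{app:hide}
Write $a_B=\sum_{B'\in\nb B}u_{B'}a_{B'}$ with $u_{B'}\in\calF$. Let $U_{B'}$, for $B'\in\nb B$, be the uniform coordinates of the input. Let $a_0$ be the contribution of the point coordinates, which does not depend on $\sigma$. Then
\[
AZ^{B,\sigma}=a_0+\sum_{B'\in\nb B}(U_{B'}+\sigma u_{B'})\,a_{B'} .
\]
For either value of $\sigma$, the coefficients $U_{B'}+\sigma u_{B'}$ are independent and uniform. So the distribution does not depend on $\sigma$.

\subsection{Proof of Lemma \ref{lem:few}}
\label{app:few}
Let $\mathcal I$ be the set of isolated blocks. For each $B\in\mathcal I$, choose a linear functional $\lambda_B$ on $\calF^s$ with $\lambda_B(a_B)=1$ and $\lambda_B(a_{B'})=0$ for all $B'\in\nb B$. Define two $\mathcal I\times\mathcal I$ matrices over $\calF$ by
\[
M(B,B')=\lambda_B(a_{B'}),\qquad W(B,B')=\binom{|B\cap B'|}{Q-1}.
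\]
The rank of $M$ is at most $s$. Also $W=NN^T$, where $N$ is the inclusion matrix between the blocks in $\mathcal I$ and the $(Q-1)$-subsets of $P$. So the rank of $W$ is at most $\binom v{Q-1}$.

Every base-$p$ digit of $Q-1$ equals $p-1$. By Lucas' theorem, $W(B,B')$ equals $1$ if $|B\cap B'|\equiv-1\pmod Q$, and it equals $0$ otherwise.

Consider the entrywise product of $M$ and $W$. Its diagonal entries equal $1$, because $k\equiv-1\pmod Q$. If $B'\ne B$ and $W(B,B')\ne0$, then $B'\in\nb B$ by (N2), and so $M(B,B')=0$. The entrywise product is therefore the identity matrix. It is also a submatrix of the Kronecker product $M\otimes W$. Hence
\[
|\mathcal I|\le\operatorname{rank}M\cdot\operatorname{rank}W\le s\binom v{Q-1}.
\]

\subsection{Proof of Lemma \ref{lem:period}}
\label{app:period}
We use Chang's lemma \cite{Chang}, \cite[Ch.~4]{TV} in the following form. Let $T$ be a subset of density $\tau>0$ in a finite abelian group. Then the characters $\chi$ with $|\E_{u\in T}\chi(u)|\ge1/2$ lie in a subgroup generated by $O(\log(2/\tau))$ characters, with an absolute implied constant.

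Set
\[
j=\left\lceil\log_4\frac8{\sqrt\alpha}\right\rceil,\quad
\eta=\frac1{32j},\quad
r=\left\lceil\frac1{2\eta^2}\ln\frac4{\eta\alpha}\right\rceil .
\]
Then $r=O(\log^3(1/\alpha))$.

\textit{Sampling.} Let $F(z)=\E_{x\in C}\phi(z-x)$. For $\mathbf x=(x_1,\dots,x_r)\in G^r$, let
\[
F_{\mathbf x}(z)=\frac1r\sum_{i=1}^r\phi(z-x_i),\qquad
H_{\mathbf x}(z)=\E_{y\in D}F_{\mathbf x}(z-y).
\]
Call $\mathbf x$ \textit{good} if $|F_{\mathbf x}-F|>\eta$ on at most an $\eta\alpha$ fraction of $G$. For $\mathbf x$ uniform in $C^r$ and fixed $z$, Hoeffding's inequality gives
\[
\Pr\bigl[|F_{\mathbf x}(z)-F(z)|>\eta\bigr]\le2e^{-2r\eta^2}\le\eta\alpha/2 .
\]
By Markov's inequality, at least half of $C^r$ is good. So the good tuples have density at least $\alpha^r/2$ in $G^r$.

If $\mathbf x$ is good, the exceptional set occupies at most an $\eta$ fraction of any set $z-D$. Also $|F_{\mathbf x}-F|\le1$ everywhere, and $h(z)=\E_{y\in D}F(z-y)$. Therefore
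\begin{equation}
\label{eq:good}
|H_{\mathbf x}(z)-h(z)|\le2\eta\quad\text{for all }z\in G.
\end{equation}

\textit{Almost periods.} By averaging, there is an $\mathbf x\in G^r$ for which
\[
T=\{u\in G:\mathbf x+(u,\dots,u)\text{ is good}\}
\]
has density at least $\alpha^r/2$. We have $H_{\mathbf x+(u,\dots,u)}(z+u)=H_{\mathbf x}(z)$. So \eqref{eq:good} gives $|H_{\mathbf x}(z)-h(z+u)|\le2\eta$ for all $u\in T$ and $z\in G$. Consequently,
\[
|h(z+u-u')-h(z)|\le4\eta\quad\text{for all }u,u'\in T,\ z\in G.
\]
Let $u_1,u'_1,\dots,u_j,u'_j$ be independent and uniform in $T$, and put
\[
\tilde h(z)=\E\, h\Bigl(z+\sum_{i=1}^j(u_i-u_i')\Bigr).
\]
Then $|\tilde h-h|\le4j\eta=1/8$ everywhere.

\textit{Truncation.} Let $\theta(\chi)=\E_{u\in T}\chi(u)$. Then
\[
\tilde h=\sum_\chi\hat h(\chi)\,|\theta(\chi)|^{2j}\chi .
\]
Let $h'$ be the part of this sum in which $|\theta(\chi)|\ge1/2$. It is real, because this set of characters is closed under conjugation. By Chang's lemma, $h'$ is determined by $O(r\log(1/\alpha))=O(\log^4(1/\alpha))$ characters, and hence by that many linear forms.

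Finally, $F$ is the convolution of $\phi$ with $(|G|/|C|)1_C$, and $|\hat h(\chi)|\le|\hat F(\chi)|$ for every $\chi$. So \eqref{eq:cs} gives $\sum_\chi|\hat h(\chi)|\le\alpha^{-1/2}$. Hence $|\tilde h-h'|\le4^{-j}\alpha^{-1/2}\le1/8$ everywhere, and $|h-h'|\le1/4$.

\subsection{Remark about the positive results of \cite{KMSY} and \cite{HLY}}
The theorem of \cite{KMSY} for uniform inputs does not constrain our functions. For uniform $z$, the set $S(z)$ has size exactly $k$ with probability $O(v^{-1/2})$, so $f$ is almost always $0$. The hard inputs of Section~\ref{sec:lower} are far from uniform.

The theorem of \cite{HLY} needs many players, and our change of field is possible only for two. Suppose that maps $\rho_1,\rho_2,\rho_3:\calF\to\F_\ell$ satisfy $\rho_1(x)+\rho_2(y)+\rho_3(w)=0$ whenever $x+y+w=0$. Then
\[
\rho_1(x)+\rho_2(y)=\rho_1(x+y)+\rho_2(0)\quad\text{for all }x,y\in\calF.
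\]
Subtracting the case $x=0$ shows that $\rho_1-\rho_1(0)$ is additive. Since $\ell\ne p$, it is zero. By symmetry all three maps are constant, so they carry no information about the inputs.

\end{document}
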